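# Positive scalar curvature and finite fundamental groups in large dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gromov–Lawson–Rosenberg conjecture for every finite group $G$ in all dimensions above a bound depending on $G$. In these dimensions a closed spin manifold with fundamental group $G$ has a metric of positive scalar curvature exactly when its Rosenberg index vanishes. An oriented manifold with non-spin universal cover always has one. The main step is at the prime 2, where we replace a manifold by an iterated edge space with links $\mathbb{RP}^3$. The method also applies to virtually torsion-free groups with a finite classifying space for proper actions.

**Contents.** 1. Introduction and statement of the main results. 2. Review of bordism and positive scalar curvature. 3. Positive scalar curvature from derived cycles. 4. Edge spaces and elementary abelian isotropy. 5. Cyclic isotropy and the conclusion at the prime 2. 6. The odd primes. 7. Proofs of the main results. 8. Open problems and future research directions.

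## 1. Introduction and statement of the main results

### 1.1. The index obstruction

Let $M$ be a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\Gamma$. If $M$ has a metric of positive scalar curvature (psc), then the Rosenberg index $\alpha(M)\in KO_n(C^*\Gamma)$ vanishes. The Gromov–Lawson–Rosenberg conjecture asserts the converse. It holds for trivial $\Gamma$ by Stolz [St1], and it fails for $\mathbb Z^4\times\mathbb Z/3$ by Schick [Sc].

For finite groups, Rosenberg [Ro] also conjectured that there is no obstruction at all when the universal cover is not spin; see also [St3, Conjecture 1.9]. Rosenberg and Stolz [RS1] proved a stable form of the spin conjecture for finite groups. If $\alpha(M)=0$, then $M\times\mathbb B^j$ is psc for some $j$, where $\mathbb B$ is a simply connected spin 8-manifold with $\hat A(\mathbb B)=1$.

### 1.2. Eta invariants and finite fundamental groups

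Botvinnik, Gilkey and Stolz [BGS] used eta invariants to settle the spin conjecture for groups with periodic cohomology. Eta invariants see only the Bott-periodic part of bordism, and for groups of higher rank there are many other classes. Progress has therefore relied on computations for particular groups:

- elementary abelian groups, by Botvinnik–Rosenberg [BR], Joachim [Jo] and Hanke [H1];
- dihedral and some other 2-groups, by Malhotra [Ma];
- atoral non-spin manifolds with abelian fundamental group of odd order, by Hanke [H2].

Eta and rho invariants also distinguish psc metrics up to bordism, once one such metric is known to exist [BG, PS]. Piazza and Vertman [PV] extended these invariants, and their invariance under psc bordism, to spaces with edge singularities. Here we use edge spaces for the existence problem on smooth manifolds.

### 1.3. Statement of the main results

**Theorem 1.1.** *For every finite group $G$ there is an integer $n_0$ such that the following holds for every closed connected manifold $M$ of dimension $n\ge n_0$ with fundamental group $G$.*

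1. *If $M$ is spin, then $M$ is psc if and only if $\alpha(M)=0$ in $KO_n(\mathbb RG)$.*
2. *If $M$ is orientable and its universal cover is not spin, then $M$ is psc.*

This follows from [RS1] and the next theorem, which cancels the Bott manifold.

**Theorem 1.2.** *Let $\Gamma$ be a virtually torsion-free group whose classifying space for proper actions has a finite $\Gamma$-CW model. There is an integer $n_0$ such that the following holds for every closed connected manifold $M$ of dimension $n\ge n_0$ with fundamental group $\Gamma$.*

1. *If $M$ is spin and $M\times\mathbb B^j$ is psc for some $j$, then $M$ is psc.*
2. *If $M$ is orientable and its universal cover is not spin, then $M$ is psc.*

The hypothesis holds for arithmetic groups and mapping class groups, with no restriction on their torsion. For secondary invariants we obtain the following.

**Corollary 1.3.** *Let $G\neq1$ be finite and let $n\equiv3\pmod 4$ be large. Every closed connected spin $n$-manifold with fundamental group $G$ carries infinitely many pairwise non-bordant psc metrics, distinguished by the Cheeger–Gromov rho invariant.*

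The proof does not compute the bordism of any group. It shows that bordism modulo psc classes is finitely generated, by induction on isotropy groups in the manner of Duflot [Du].

At the prime 2 we replace a manifold by an edge space with link $\mathbb{RP}^3$, in such a way that positive scalar curvature passes back to the manifold. After finitely many replacements the bordism theory is that of a finite complex (Section 4). Cyclic isotropy needs a separate argument (Section 5). At odd primes we use equivariant complex bordism (Section 6).

We give no explicit value of $n_0$ and make no claim in smaller dimensions.

## 2. Review of bordism and positive scalar curvature

### 2.1. Positive classes

Let $(\Omega,k)$ be either $(MSpin,ko)$ or $(MSO,H\mathbb Z)$, with its orientation $D:\Omega\to k$. The ring $k_*$ is Noetherian, and $D$ is onto on coefficients. In the spin case we put $\beta=D[\mathbb B]$.

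For a space $Z$, let $\Omega^+_*(Z)$ be the subgroup of classes represented by psc manifolds. Then $k_*^+(Z)=D\Omega_*^+(Z)$ is a $k_*$-module.

**Theorem 2.1** (Stolz, Jung; see [RS2, Theorem 4.11], [St2], [F]). *Let $M$ be closed and connected, of dimension $n\ge5$, with fundamental group $\Gamma$. Assume that $M$ is spin, respectively oriented with non-spin universal cover. Then $M$ is psc if and only if $D[M]\in k_n^+(B\Gamma)$.*

Call $Z$ *good* if $D\Omega_*(Z)/k_*^+(Z)$ is finitely generated over $k_*$. Finite complexes are good. A space $Z$ is good if $D\Omega_*(Z)$ is generated by finitely many elements together with the images of finitely many good spaces. We write $X_{h\Lambda}$ for the Borel construction.

**Theorem 2.2.** *If $G$ is a finite group and $F$ is a finite $G$-complex, then $F_{hG}$ is good.*

We prove this one prime at a time. Until Section 7, all groups and spectra are localized at a prime $p$. By transfer we may assume that $G$ is a $p$-group.

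We use two standard facts without comment. First, for compact Lie groups, products and restrictions of finite complexes are finite up to equivariant homotopy [Il]. Second, let $V$ be a spin representation of $\Lambda$, or a complex one when we use $MU$. By the Gysin sequence, the kernel of the Euler class $e(V)$ on the homology of $X_{h\Lambda}$ is the image of the homology of $(X\times S(V))_{h\Lambda}$.

### 2.2. Twisted spin bordism

Let $p=2$. Put $\mathbb K=K(\mathbb Z/2,2)$ in the spin case. In the oriented case let $\mathbb K$ be a point and ignore all twists.

The map $BSO\to\operatorname{Pic}(\Omega)$ factors through an infinite loop map on $\mathbb K$, that is, through a family $\Omega^{tw}$ of $\Omega$-modules. A *twisted spectrum* is a family $d$ of spectra over $\mathbb K$. It determines the $\Omega$-module
$$\Omega(d)=\operatorname{colim}_{\mathbb K}(d\wedge\Omega^{tw}).$$
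Addition on $\mathbb K$ gives a product of twisted spectra, which $\Omega(-)$ turns into $\otimes_\Omega$. We call $d$ *finite* if it is a compact object.

A space $Z$ with a twist $w:Z\to\mathbb K$ and a virtual bundle $\xi$ gives a twisted spectrum $(Z,w)^\xi$. Its $\Omega$-homology consists of manifolds $N\to Z$ with a $w$-twisted spin structure on $TN\oplus\xi$. Maps of spaces over $\mathbb K$ and transfers give maps of twisted spectra. Thom isomorphisms do not, and we must keep track of this.

**Lemma 2.3.** *Let $\theta:d\to c$ be a map of twisted spectra, with $c$ finite. Then there are a finite $d'$ and a map $d'\to d$ such that*
$$\Omega_*(d)=\ker\theta_*+\operatorname{im}\Omega_*(d').$$
*If $d$ is a twisted complex of finite type, $d'$ can be taken to be a skeleton.*

*Proof.* Hebestreit and Joachim [HJ] extended the Anderson–Brown–Peterson splitting [ABP] to families over $\mathbb K$. Their theorem says that $MSpin^{tw}$ is 2-locally a sum of suspensions of twisted $ko$, twisted $ko\langle2\rangle$, and $H\mathbb F_2$. Likewise $MSO$ is a sum of suspensions of $H\mathbb Z$ and $H\mathbb F_2$.

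For each of these finitely many theories $h$, the image of $h_*(d)\to h_*(c)$ is finitely generated over $k_*$. Choose $d'$ so that it carries preimages of generators for every $h$. ∎

The same splittings show that $D:\Omega_*(Z)\to k_*(Z)$ is onto at $p=2$.

## 3. Positive scalar curvature from derived cycles

### 3.1. Derived cycles

Let $\Lambda$ be a compact Lie group with Lie algebra $\mathfrak l$, and let $X$ be a $\Lambda$-complex with finite isotropy. A *derived cycle* over $X$ consists of:

- a $\Lambda$-manifold $\Xi$ with an equivariant map to $X$;
- a $\Lambda$-vector bundle $W$ over $\Xi$, with an equivariant section $f$ whose zero set is compact;
- a spin structure, respectively an orientation, on the Borel construction of $T\Xi-\mathfrak l-W$.

We allow shrinking $\Xi$ around $f^{-1}(0)$. We also allow replacing $\Xi$ by the total space of a bundle $W'$, and $(W,f)$ by $(W\oplus W',f\oplus\mathrm{id})$. Thus $W$ may be taken to be a representation, and may be enlarged. Bordisms, relative cycles and twisted cycles are defined in the same way.

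If the action on $\Xi$ is free, a generic perturbation of $f$ has a smooth zero set. Its quotient defines a class in $\Omega_*(X_{h\Lambda})$, and every class arises in this way. Let $\mathcal N\subset\Omega_*(X_{h\Lambda})$ be the subgroup of classes that bound a derived cycle, not necessarily free.

Adding a spin representation $V$ to $W$, with the zero section, gives a cycle $e(V)\Xi$. In particular $e(V)\mathcal N\subset\mathcal N$.

For the rest of this section we are in one of two cases.

- $p=2$ and $\Lambda=Sp(1)$.
- $p$ is odd and $\Lambda$ is a torus. Here all representations are complex, and $T\Xi-W$ is stably a difference of complex $\Lambda$-bundles. Free cycles then define classes in $MU$, hence in $MSO\simeq MSpin$.

Fix a central subgroup $E=Z_1\times\dots\times Z_r$ with $Z_i\cong\mathbb Z/p$ and $r\geq1$. Let $X$ be a finite complex whose isotropy groups are $p$-groups, with all their elements of order $p$ in $E$.

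A representation has *type $0$* if $E$ acts trivially. It has *type $i\ge1$* if $Z_i$ acts freely on its sphere and $Z_j$ acts trivially for $j>i$. Every representation is a sum of representations of types $0,\dots,r$.

If each $V_i$ has type $i$, then $\Lambda$ acts freely on $X\times\prod_{i\ge1}S(V_i)$. Indeed, an element of $E$ whose first nontrivial coordinate is the $i$-th acts freely on $S(V_i)$. So a derived cycle gives a class
$$\sigma_V(\Xi)=\Big[\Xi\times\prod_iS(V_i)\Big]\in\Omega_*(X_{h\Lambda}).$$
If each $V_i'$ has type $i$, then
$$\sigma_V(\Xi)=\sigma_{V\oplus V'}\big(e(V')\Xi\big).\tag{3.1}$$

Fix nonzero representations $L_i$ of type $i$, and write $mL=(m_1L_1,\dots,m_rL_r)$. Let $\Sigma(X)$ be the span of all the classes $\sigma_{mL}(\Xi)$.

### 3.2. Producing rotational symmetry

The quadratic map in the next proof is that of Ferus, Karcher and Münzner [FKM].

**Lemma 3.1.** *Let $W_0$ have type $0$, let $U_i\ne0$ have type $i$, and suppose $U_1=Cl(W_0)\otimes_{\mathbb R} U'$ for a representation $U'$. Let $\Xi$ be a derived cycle with $W=W_0\oplus\bigoplus_im_0U_i$, where $m_0\geq1$. If all $m_i\ge m_0+3$, then $\sigma_{mU}(\Xi)\in\Omega^+_*(X_{h\Lambda})$.*

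*Proof.* Write a point of $S(m_iU_i)$ as $(w_i,v_i)$, with $w_i\in m_0U_i$ and $v_i\in U_i\otimes\mathbb R^{m_i-m_0}$.

For $a\in W_0$, Clifford multiplication $J(a)$ is symmetric, and we use the convention $J(a)^2=|a|^2$. Define $q(v_1)\in W_0$ by
$$\langle q(v_1),a\rangle=\langle J(a)v_1,v_1\rangle .$$
The map $q$ is $\Lambda$-equivariant and $O(m_1-m_0)$-invariant.

Suppose $v_1\ne0$, and let a unit vector $a$ annihilate the derivative of $q$ along the sphere through $v_1$. Then $J(a)v_1=\pm v_1$, so $\langle q(v_1),a\rangle\neq0$. Hence the image of this derivative and the vector $q(v_1)$ together span $W_0$.

On $\Xi\times\prod S(m_iU_i)$ consider the section
$$\big(f_0-\varepsilon_0q(v_1),\ f_1-\varepsilon_1w_1,\ \dots,\ f_r-\varepsilon_rw_r\big)+g.$$
Here the $\varepsilon_i>0$ are small, and $g$ is a small equivariant map independent of $v_1$. We claim that at $g=0$ the derivative in all variables, including $\varepsilon$ and $g$, is onto at each zero.

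- If $v_1\neq0$, the first component is covered by the previous paragraph. The component $f_i-\varepsilon_iw_i$ is covered by varying $(w_i,v_i)$ and $\varepsilon_i$.
- If $v_1=0$, then $|w_1|=1$, and $\Lambda$ acts freely on the variables other than $v_1$. A finite-dimensional space of maps $g$ then covers all of $W$.

By Sard's theorem a generic choice gives a closed manifold $M$ representing $\sigma_{mU}(\Xi)$. The group $SO(3)$ acts on $M$ by rotating the first three columns of $v_1$. The same transversality argument shows that these columns vanish only in positive codimension.

Now $SO(3)$ fixes the point of $\Xi$, and $\Lambda$ has finite isotropy on $\Xi$. So the action is nontrivial on every component of $M$. By Lawson and Yau [LY], $M$ is psc.

It remains to find a spin representative when $p$ is odd and $\Omega=MSpin$. The class $w_2(M)$ is the reduction of $c_1$ of a $\Lambda$-line bundle on $\Xi$. An odd power of this bundle has trivial isotropy actions. Hence there is an $SO(3)$-invariant map $M\to\mathbb{CP}^N$, with $N$ even, that pulls $w_2(\mathbb{CP}^N)$ back to $w_2(M)$.

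Choose a spin manifold $Q\to\mathbb{CP}^N$ that is oriented bordant to $2^j$ copies of the identity. Move $Q$ so that it is transverse to $M$ and to the fixed set of $SO(3)$. Then $M\times_{\mathbb{CP}^N}Q$ is spin and represents $2^j[M]$. It is psc by [LY]. ∎

**Proposition 3.2.** *There are representations $V_i$ of type $i$ such that $D\Sigma(X)$ lies in the sum of $k_*^+(X_{h\Lambda})$ and the images of the groups $D\Omega_*\big((X\times S(V_i))_{h\Lambda}\big)$, $1\le i\le r$.*

*Proof.* By the Pontryagin–Thom construction, a derived cycle has a class in $\widehat N=\pi_*(k\wedge X_+)^{h\Lambda}$. Each $D\sigma_V$ factors through this class.

For any nonzero $V_i$ of type $i$, the module $\widehat N$ is finitely generated over the graded Noetherian ring
$$k[[V]]=k_*[[e(V_1),\dots,e(V_r)]].$$
Indeed, by induction on cells it suffices to check this for $k^*(BA)$, with $A$ an isotropy group. There it follows from the Gysin sequences, since $A$ acts freely on $\prod S(V_i)$.

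Choose cycles $\Xi_1,\dots,\Xi_s$ that generate the $k[[L]]$-span of all derived cycles. By (3.1), the classes $D\sigma_{mL}(\Xi_j)$ span a $k_*$-module containing $D\Sigma(X)$.

We may assume that the $\Xi_j$ have a common representation $W=\bigoplus W_i$, decomposed by type. Put
$$U_1=Cl(W_0)\otimes(L_1\oplus W_1),\qquad U_i=L_i\oplus W_i\quad(i\ge2),$$
and write $U_i=L_i\oplus U_i''$. Then $\sigma_{mL}(\Xi_j)=\sigma_{mU}(e(mU'')\Xi_j)$.

The $k[[U]]$-span of all the cycles $e(mU'')\Xi_j$ is generated by finitely many of them. These satisfy the hypothesis of Lemma 3.1 for a common $m_0$. By (3.1), $D\Sigma(X)$ lies in the $k_*$-span of their images under the maps $D\sigma_{mU}$.

Such an image is positive if all $m_i\ge m_0+3$. Otherwise it comes from $X\times S((m_0+3)U_i)$ for some $i$. ∎

**Lemma 3.3.** *If $r=1$, then $\mathcal N\subset\Sigma(X)$.*

*Proof.* Let the free $\Lambda$-manifold $\widetilde M$ bound the derived cycle $(\Theta,f)$. For large $m$ there is an equivariant map $s:\Theta\to mL_1$ that does not vanish on $\widetilde M$. Then $\Xi=(\Theta,f\oplus s)$ is a cycle without boundary.

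On the free manifold $\Theta\times S(mL_1)\times[0,\infty)$ consider the section $(f,\ s-\rho v)$, where $v\in S(mL_1)$ and $\rho\ge0$. It has compact zero set, and it gives a bordism between $\widetilde M$ and $\Xi\times S(mL_1)$. ∎

## 4. Edge spaces and elementary abelian isotropy

In this section $p=2$. Let $B$ be a finite complex with principal $SO(3)$-bundles $P_1,\dots,P_r$. Put
$$\mathcal G_i=B\times_{BSO(3)}BSp(1),\qquad\mathcal G=\mathcal G_1\times_B\dots\times_B\mathcal G_r .$$
The fibre of $\mathcal G\to B$ is $B(\mathbb Z/2)^r$.

**Theorem 4.1.** *The space $\mathcal G$ is good.*

### 4.1. One factor

Let $r=1$ and drop the index. Let $H$ be the quaternionic line bundle over $\mathcal G$. Its sphere bundle is $P$.

Let $\mathrm{ad}$ be the adjoint bundle of $P$, and put $\tau=w_2(\mathrm{ad})$. The twist $\tau$ is trivialized over $\mathcal G$, hence over $P$. We therefore have maps of twisted spectra over $B$,
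$$(\mathcal G,0)^{\mathrm{ad}}\xrightarrow{(\pi_0,\pi_1)}(B,0)^{\mathrm{ad}}\vee(B,\tau)^{\mathrm{ad}}\xrightarrow{t_0+t_1}(P,0),\tag{4.1}$$
where the $\pi_\nu$ are projections and the $t_\nu$ are transfers.

Let $d$ be the cofibre of the composite, and let $c$ be the cofibre of the second map. Then $c$ is finite, and there is a map $\theta:d\to c$. Geometrically these have the following meaning.

- A $c$-cycle is a manifold $M_0\to P$ with boundary $P|_{N^0}\sqcup P|_{N^1}$. The two parts carry the two spin structures of the fibre $\mathbb{RP}^3$. Coning off the fibres gives a simple edge space with link $\mathbb{RP}^3$.
- A $d$-cycle is a $c$-cycle together with identifications of $N^0$ and $N^1$ with a single spin manifold $N\to\mathcal G$.

For a closed spin manifold $N\to\mathcal G$, choose a transverse section $\varphi$ of $H$. Choose a cutoff function $\chi$ on $[-1,1]$ that equals $1$ near $0$ and $0$ near $\pm1$. Define
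$$Y(N)=\big\{(t,[u:v])\in[-1,1]\times\mathbb P_{\mathbb R}(\mathbb R\oplus H)\ :\ tu+\chi(t)\langle\varphi,v\rangle=0\big\}.$$
This is a manifold over $N$ of dimension $\dim N+4$.

Let $\lambda$ be the tautological real line bundle. We map $Y(N)$ to $\mathcal G$ by the quaternionic line bundle $\lambda\otimes H$.

**Lemma 4.2.** *There is an equivalence $\Omega(d)\simeq\Omega\wedge\mathcal G_+$ of $\Omega$-modules over $B$ that sends a cycle $(M_0,N)$ to $M_0\cup Y(N)$.*

*Proof.* The stable vertical tangent bundle of $\mathbb P_{\mathbb R}(\mathbb R\oplus H)$ is $\lambda\oplus(\lambda\otimes H)$, and the equation is a section of $\lambda$. Hence $TY(N)\cong TN\oplus(\lambda\otimes H)$ stably, and $Y(N)$ is spin.

At $t=\pm1$ the equation reads $\pm u=0$, so both ends are $P|_N$. The cancellations of $\lambda$ at the two ends differ by the automorphism $-1$ of $\lambda$. This automorphism reverses the orientation and changes the spin structure by $w_1(\lambda)$. So the boundary of $Y(N)$ is $t_0\pi_0N+t_1\pi_1N$, up to an overall sign.

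The coordinate $v$ is a section of $\lambda\otimes H$. On $Y(N)$ it vanishes transversely along $\{t=0,\ v=0\}=N$. Removing a tubular neighbourhood of this set gives a bordism over $P$ from $S(H)|_N$ to the two ends.

Now $\Omega\wedge\mathcal G_+$ is the cofibre of the Gysin map $N\mapsto S(H)|_N$. Our bordism is a transverse perturbation of the $Sp(1)$-equivariant equation $tu=0$, so it is defined universally over $BSp(1)$. Its Pontryagin–Thom construction is an $\Omega$-linear homotopy over $B$ between the Gysin map and the composite (4.1). This identifies the cofibres as stated. ∎

### 4.2. Metrics on the connecting piece

**Lemma 4.3.** *Let $N\to\mathcal G$ be closed, and let $C\to B$ be compact with $\partial C=N\sqcup N\sqcup N'$. Then $Y(N)\cup P|_C$ has a psc metric that is a product near its boundary $P|_{N'}$. The boundary metric can be any connection metric over $N'$, once its round fibres are made small enough.*

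*The same holds for orbifolds $N$ and $C$, provided the local groups act trivially on $H$ and $P$.*

*Proof.* Our manifold projects to $(N\times[-1,1])\cup C$. Away from $N_0=\varphi^{-1}(0)\times\{0\}$ this projection is a bundle of round projective spaces $\mathbb{RP}^3$.

Near $N_0$ use $A=(t,\varphi)\in\mathbb R\oplus H$ as normal coordinate. The part of the manifold over a tubular neighbourhood is then a bundle over $N_0$. Its structure group lies in $O(5)$, and its fibre is
$$\Delta=\{(A,[y])\in D^5\times\mathbb{RP}^4:\ A\perp y\}.$$

The boundary $\partial\Delta$ is $O(5)$-homogeneous, and its normal homogeneous metric is psc. It has two Riemannian submersions with totally geodesic round fibres. One maps to $\mathbb{RP}^4$ with fibre $S^3$, and the other maps to $S^4$ with fibre $\mathbb{RP}^3$.

Scale totally geodesic fibres of positive scalar curvature by a factor $s\le1$. The scalar curvature becomes
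$$\mathrm{scal}_{\mathrm{base}}+s^{-1}\mathrm{scal}_{\mathrm{fibre}}-s|\mathcal A|^2,$$
where $\mathcal A$ is the O'Neill tensor. So shrinking such fibres preserves psc.

The space $\Delta$ is a $D^4$-bundle over $\mathbb{RP}^4$. Small torpedo metrics on its fibres give an invariant psc metric, whose boundary is the normal metric with the $S^3$-fibres shrunk. Expand these fibres again along a long collar. We obtain an invariant psc metric on $\Delta$ that is a product near the boundary and restricts to the normal metric.

After scaling $\Delta$ down, the $\Delta$-bundle over $N_0$ is psc. Its boundary is a connection metric with fibre $\mathbb{RP}^3$ over the $S^4$-bundle. Along a further collar, shrink these fibres as much as we like.

Extend the base metric and the connection over the rest of the base. For small enough fibres the resulting connection metric is psc. Every step uses only connection metrics, scaling and collars, so it applies equally in orbifold charts. ∎

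### 4.3. Iterated edges

*Proof of Theorem 4.1.* Multiplying the maps $\theta_i:d_i\to c_i$ over $B$ gives a map $\theta$ of twisted spectra with finite target. By Lemma 4.2, the $\Omega$-homology of its source is $\Omega_*(\mathcal G)$.

By Lemma 2.3, $\Omega_*(\mathcal G)$ is the sum of $\ker\theta_*$ and the image of some $\Omega_*(d')$ with $d'$ finite. Under $D$, the second summand factors through $\pi_*(\Omega(d')\otimes_\Omega k)$, which is finitely generated. So it suffices to prove that $\ker\theta_*\subset\Omega_*^+(\mathcal G)$.

Let $\mathcal E^{(i)}$ be the $\Omega$-homology of the product over $B$ of $c_1,\dots,c_i,\mathcal G_{i+1},\dots,\mathcal G_r$. Then $\theta_*$ is the composite
$$\Omega_*(\mathcal G)=\mathcal E^{(0)}\xrightarrow{\theta_1}\mathcal E^{(1)}\to\dots\xrightarrow{\theta_r}\mathcal E^{(r)} .$$

As in Baas–Sullivan theory, a cycle for $\mathcal E^{(i)}$ is a manifold with corners whose $j$-th face, for $j\le i$, is a pullback of $P_j$. These fibrations are compatible at the corners. Coning off their fibres gives a closed orbifold, locally a product of a manifold with copies of $\mathbb R^4/\pm1$.

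Call a class *positive* if it has a representative whose orbifold has a psc metric. The zero class is positive. It therefore suffices to show that **if $\theta_ix$ is positive, then $x$ is positive.** In what follows, all spaces are orbifolds with singularities of index $j<i$. Their local groups act trivially on $H_i$ and $P_i$.

By Lemma 4.2, write $x=[M_0\cup Y(N)]$, so that $\theta_ix=[M_0;N,N]$. Let this cycle be bordant to a positive cycle $(M_0';N^0,N^1)$. Let $C$ be the induced bordism from $N\sqcup N$ to $N^0\sqcup N^1$. Then $M_0$ is bordant relative to its boundary to $M_0'\cup P_i|_C$. Hence
$$x=\big[\,M_0'\ \cup\ P_i|_C\ \cup\ Y(N)\,\big].$$

The edge $N^0\sqcup N^1$ has codimension four in the psc orbifold obtained from $M_0'$. Apply the Gromov–Lawson deformation along this edge [GL]. The deformation is valid for arbitrary normal bundles [EF] and respects the local groups [BB].

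It gives a psc metric on $M_0'$ that is a product near the $i$-th face. On that face the metric is a connection metric with arbitrarily small round fibres. Lemma 4.3 extends it over $P_i|_C\cup Y(N)$. Thus $x$ is positive. ∎

## 5. Cyclic isotropy and the conclusion at the prime 2

We continue with $p=2$.

### 5.1. Cyclic isotropy

**Lemma 5.1.** *Let $\Lambda$ be $Sp(1)$, $SO(3)$ or $O(2)$. Let $X$ be a finite $\Lambda$-complex, or pair of complexes, whose isotropy groups are cyclic 2-groups. If $\Lambda=O(2)$, assume that they lie in $SO(2)$. Let $w=w_2(\xi)$ for an oriented representation $\xi$.*

*Then there is a map from $(X_{h\Lambda},w)$ to a finite twisted spectrum whose kernel on $\Omega_*$ lies in $\mathcal N$.*

*Proof.* We use induction on the largest order of an isotropy group. For a free action take the identity.

*Reduction.* Let $X^s$ be the non-free part of $X$. The Borel construction of $(X,X^s)$ is finite. Given a map as required for $X^s$, its pushout along $X^s\to X$ is therefore a map as required for $X$.

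For $\Lambda\ne SO(3)$, the set $X^s$ is the fixed set of the central subgroup $Z$ of order two. For $SO(3)$, it is induced from the corresponding fixed set for $O(2)$. So we may assume that $\Lambda\neq SO(3)$ and that $Z$ acts trivially.

*The case $w=0$.* The group $\bar\Lambda=\Lambda/Z$ is $SO(3)$ or $O(2)$, and it acts on $X$ with smaller isotropy. Let $\tau$ be the class of the extension $\Lambda\to\bar\Lambda$. Every class in $H^2(B\bar\Lambda;\mathbb F_2)$ is $w_2$ of an oriented representation. As in (4.1), there are maps
$$\pi_0:(X_{h\Lambda},0)\to(X_{h\bar\Lambda},0),\qquad\pi_1:(X_{h\Lambda},0)\to(X_{h\bar\Lambda},\tau).$$

Let $\widetilde M$ be a free cycle. Let $\lambda$ be the real line bundle over $\widetilde M/Z$ associated with the double cover. Consider the derived bordism whose manifold is $\lambda\times[-1,1]$, whose bundle is $\lambda$, and whose section is
$$(u,t)\longmapsto(|u|^2-t)\,u .$$

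At $t=-1$ the zero set is $\widetilde M/Z$. At $t=1$ it consists of $\widetilde M$ and a second copy of $\widetilde M/Z$. Along the second copy the derivative on $\lambda$ is $-1$, which reverses the orientation and changes the spin structure by $\lambda$.

So $\widetilde M$ is derived bordant to the sum of $\pi_0\widetilde M$ and $\pi_1\widetilde M$, regarded as $\Lambda$-cycles on which $Z$ acts trivially. If both of these lie in $\mathcal N$ for $\bar\Lambda$, then $[\widetilde M]\in\mathcal N$. Composing $(\pi_0,\pi_1)$ with the maps given by the induction hypothesis proves this case.

*General $w$.* Apply the reduction and the case $w=0$ to the pair $X\times(D\xi,S\xi)$. Then apply Lemma 2.3 and the Thom isomorphism, which preserves $\mathcal N$. We find that $\Omega_*(X_{h\Lambda},w)$ is the sum of $\mathcal N$ and the image of a finite skeleton.

Choose a spin representation $U$ on which $Z$ acts by $-1$, so large that $e(U)$ vanishes on this skeleton. Then $e(U)\,\Omega_*(X_{h\Lambda},w)\subset\mathcal N$.

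The boundary map of the cofibration $S(U)_+\to S^0\to S^U$ gives a map of twisted spectra
$$(X_{h\Lambda},w)\longrightarrow\Sigma\big((X\times S(U))_{h\Lambda},w\big)^{-U}.$$
Its target is finite, because $X\times S(U)$ is free. Its kernel on $\Omega_*$ is the image of $e(U)$. ∎

**Corollary 5.2.** *Let $X$ be a finite $Sp(1)$-complex whose isotropy groups are cyclic 2-groups. Then $X_{hSp(1)}$ is good.*

*Proof.* By Lemmas 5.1 and 2.3, its bordism is the sum of $\mathcal N$ and the image of a finite complex. By Lemma 3.3 and Proposition 3.2, $D\mathcal N$ lies in the sum of $k^+_*$ and the image of $(X\times S(V_1))_{hSp(1)}$. This last space is finite. ∎

### 5.2. Proof of Theorem 2.2 at the prime 2

By Mathew, Naumann and Noel [MNN], the Borel theories of $ko$ and $H\mathbb Z$ are nilpotent for the family of cyclic and elementary abelian subgroups. This means that there is a finite $G$-complex $F'$, with isotropy in this family, such that $k\wedge F'_+\to k$ has a Borel-equivariant section.

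Embed $G$ in $Sp(N)$. Put $K=Sp(1)^N$ and $X=Sp(N)\times_G(F\times F')$. The map $X_{hK}\to(F\times F')_{hG}$ is a quaternionic flag bundle, so it is onto on $k_*$. It therefore suffices to prove the following.

*If the isotropy groups of a finite $K$-complex $X$ are cyclic 2-groups or elementary abelian 2-groups, then $X_{hK}$ is good.*

All involutions of $K$ lie in its centre $\{\pm1\}^N$. We use induction on the number of central subgroups $E$ of rank at least two with $X^E\neq\emptyset$.

Suppose there are none. The non-free part of $X$ is then the disjoint union of the sets $X^Z$, with $Z$ central of order two. It suffices to treat each $X^Z$, since the relative homology is finitely generated. Choose a factor of $K$ to which $Z$ maps injectively. The other factors act freely on $X^Z$, and we divide by them and apply Corollary 5.2.

Otherwise choose $E$ maximal, of rank $r\geq2$. All isotropy groups on $X^E$ equal $E$. Choose $r$ factors of $K$ such that $E$ maps isomorphically onto their centre. The remaining factors act freely on $X^E$, and the quotient is a principal $SO(3)^r$-bundle over a finite complex. So $\mathcal G=(X^E)_{hK}$ is good by Theorem 4.1.

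Choose a representation $V$ of $K$ with the following properties:

- $V^E=0$;
- $V^A\neq0$ for each isotropy group $A$ of $X\setminus X^E$;
- $V|_E$ contains eight copies of each nontrivial real character of $E$.

Such a $V$ exists by Frobenius reciprocity. For each $A$, use a character of the centre that is trivial on the central elements of $A$ and nontrivial on $E$.

Put $e=e(V)$. By induction on cells, $e$ is nilpotent on the relative homology of $(X,X^E)_{hK}$.

*Claim: the submodules $e^jk_*(\mathcal G)$ stabilize.*

First restrict to the fibre $BE$. For a real line summand $\chi$ of $V$, reflection in $\chi$ gives $e=-\chi e$, where $\chi\in k^0(BE)$. Apply this to three nontrivial characters $\chi_1,\chi_2,\chi_1\chi_2$. The result is $2e=0$.

In the spin case $\beta\,e(8\chi)=\pm8(1-\chi)$, so also $\beta e^2=0$. The base of $\mathcal G$ is finite, so $2e$ and $\beta e^2$ are nilpotent on $\mathcal G$.

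Hence, for some $a$, the class $e^a$ is killed by $2^a$ and by $\beta^a$. Two Bockstein sequences show that multiplication by $e^{2a}$ factors through the homology of $\mathcal G$ with coefficients in $k/(2^a,\beta^a)$. In the oriented case we omit $\beta$.

This coefficient spectrum has finitely many nonzero homotopy groups, and all of them are finite. Moreover, $H_*(\mathcal G;\mathbb F_2)$ is dual to a finitely generated module over $\mathbb F_2[e(H_1),\dots,e(H_r)]$. So $e^{2a}k_*(\mathcal G)$ is Artinian over $\mathbb Z[e(H_1),\dots,e(H_r)]$, and the claim follows.

Let $I$ be the image of $k_*(\mathcal G)$ in $k_*(X_{hK})$. By nilpotence and the claim, $e^jk_*(X_{hK})\subset e^jI$ for large $j$. Therefore
$$k_*(X_{hK})=I+\ker e^j=I+\operatorname{im}k_*\big((X\times S(jV))_{hK}\big).$$
The space $X\times S(jV)$ has no $E$-fixed points, so the induction hypothesis applies to it. ∎

## 6. The odd primes

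Let $p$ be odd. Then $MU_*(Z)\to\Omega_*(Z)$ is onto for every space $Z$.

### 6.1. Coefficient rings

Put $R=MU_*$ and $I_n=(v_0,\dots,v_{n-1})$, where $v_0=p$ and $I_0=0$. For an abelian compact Lie group $A$, let $R_A$ be the homotopical $A$-equivariant complex bordism ring.

By Löffler and Comezaña [Co], $R_A$ is a free $R$-module concentrated in even degrees. For a surjective character $\chi:A\to S^1$, the Gysin sequence is therefore short exact:
$$0\to R_A/I_n\xrightarrow{e(\chi)}R_A/I_n\to R_{\ker\chi}/I_n\to0 .\tag{6.1}$$
It follows that the Euler classes of linearly independent characters of a torus form a regular sequence modulo $I_n$. It also follows that $e(\chi\chi')\in(e(\chi),e(\chi'))$.

Fix a torus $T$ and an elementary abelian $p$-subgroup $E$ of rank $r\ge1$. Choose characters $L_1,\dots,L_r$ of $T$ restricting to a basis of $E^*$, and put $J=(e(L_1),\dots,e(L_r))$. Let $\mathcal F$ be the family of finite $p$-subgroups of $T$ whose elements of order $p$ lie in $E$.

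Call an $R_T$-module *negligible* if it is killed by $e(V)$ for some representation $V$ with $V^E=0$. Negligible modules form a Serre class.

We write $H^j_J$ for Čech local cohomology. A module has *bounded $e$-torsion* if a single power of $e$ kills every element that is killed by some power of $e$.

The proof of part (b) below uses Drinfeld's level structures [Dr]; compare [HM].

**Lemma 6.1.** *Let $A\in\mathcal F$.*

(a) *$R_A/I_n$ has bounded $e(V)$-torsion for every representation $V$.*

(b) *$H^j_J(R_A/I_n)$ is negligible for $j<r$.*

*Proof.* (a) It suffices to treat a single character $\chi$, of order $m$ on $A$.

Embed $A$ in $T\times S^1$, using $\chi$ for the last coordinate, and extend $\chi$ by the last projection. Then $\chi^m$ is part of a basis of the characters that vanish on $A$. Let $\widehat A$ be the common kernel of the other members of this basis.

Put $S=R_{\widehat A}/I_n$ and $y=e(\chi)$. By (6.1), $R_A/I_n=S/e(\chi^m)$. The element $y$ is a non-zero-divisor on $S$, and $v_n$ is a non-zero-divisor on $S/y$.

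The leading term of the series $[m](y)$ modulo $I_n$ is $v_n^ay^b$ for some $a,b$. Applying (6.1) for $S^1$ repeatedly and pulling back along $\chi$, we get
$$e(\chi^m)=y^b\psi,\qquad\psi\equiv v_n^a\pmod y.$$
So $y$ is a non-zero-divisor on $S/\psi$. Hence the $y$-power torsion of $S/y^b\psi$ is killed by $y^b$.

(b) If $A\not\supset E$, then $R_A$ itself is negligible. So assume $A\supset E$. Then $A^*$ has rank $r$.

Choose generators $x_1,\dots,x_l$ of $A^*$ with relations $px_i=y_i\in\langle x_1,\dots,x_{i-1}\rangle$. They embed $A$ in a torus $T^l$. Let $f_i$ be the Euler class of $px_i-y_i$, and put $\widehat S=(R/I_n)[[e(x_1),\dots,e(x_l)]]$.

Consider an $R/I_n$-algebra $\mathcal O$ with a homomorphism $e$ from a finite abelian $p$-group $Q$ of rank $s$ to the formal group over $\mathcal O$. Call $\mathcal O$ a *level ring* if it is complete for the ideal $\mathfrak j=(e(Q))$ and
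$$\operatorname{gr}_{\mathfrak j}\mathcal O=(R/I_{n+s})[t_1,\dots,t_s],$$
where the $t_a$ are the leading forms of $e$ on a minimal generating set of $Q$. A level ring is a domain.

We first construct level rings $\mathcal O_s$ for $Q=(\mathbb Z/p)^s$, starting from $\mathcal O_0=R/I_n$. Over $\mathcal O_s$, the series $[p](x)$ is a series in $x^{p^n}$ that vanishes at the distinct elements $e(a)$. Hence
$$[p](x)=g(x)\prod_{a\in Q[p]}(x-e(a))^{p^n},\qquad g(0)\equiv v_{n+s}\pmod{\mathfrak j}.\tag{6.2}$$
Put $\mathcal O_{s+1}=\mathcal O_s[[x]]/(g)$.

From now on we require a level ring of rank $s$ to be an $\mathcal O_s$-algebra, compatibly with $e$ on $Q[p]$. Then (6.2) holds over it.

Now adjoin to a level ring a generator $x$ with relation $px=y$, where $y\in Q$. The corresponding series is a nonzero element of the domain $\mathcal O[[x]]$. There are two cases.

- If $y\notin pQ$, we may take the leading form of the relation to be $-t_1$. The quotient is a level ring of the same rank, with the same $Q[p]$.
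- If $y\in pQ$, translate $x$ so that $y=0$. By (6.2), the quotient is filtered by copies of $\mathcal O$ and by $\mathcal O[[x]]/(g)$. The latter is a level ring for $Q\times\mathbb Z/p$.

By induction, $(f_1,\dots,f_l)$ is a regular sequence in $\widehat S$, and $\widehat S/(f)$ has a finite filtration by level rings for quotients $Q$ of $A^*$.

The sequence $(f)$ is also regular in $R_{T^l}/I_n$, with quotient $R_A/I_n$. The map $R_{T^l}/I_n\to\widehat S$ induces an isomorphism on local cohomology at $(e(x_1),\dots,e(x_l))$. This ideal and $J$ have the same image in $R_A$. So it suffices to prove (b) for each level ring.

If $Q$ has rank $r$, then $\mathfrak j$ is generated by a regular sequence of length $r$, and $H^j_{\mathfrak j}=0$ for $j<r$. If $Q$ has smaller rank, the kernel of $A^*\to Q$ contains a character outside $pA^*$. This character is nontrivial on $E$, and its Euler class vanishes in the level ring. ∎

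### 6.2. Local cohomology of finite complexes

The embedding in the next proof is modelled on Henn, Lannes and Schwartz [HLS].

**Proposition 6.2.** *Let $X$ be a finite $T$-complex, or pair of complexes, with isotropy in $\mathcal F$. Then $H^j_J(MU_T^*(X))$ is negligible for $j<r$.*

*Proof. Step 1: constant isotropy $A$.* Put $B=X/T$, and let $\theta_1,\dots,\theta_l$ be a basis of $(T/A)^*$. Then $X$ is the fibre product over $B$ of the circle bundles of $\theta_i\otimes\gamma_i$, for certain line bundles $\gamma_i$ on $B$.

By flatness, $MU_T^*(B)=R_T\otimes_RMU^*(B)$. Filter $MU^*(B)$ by skeleta. The quotients are finitely presented $MU_*MU$-comodules. By Landweber's filtration theorem [La], we can refine the filtration so that its quotients are suspensions of modules $R/I_n$.

On the resulting quotients $R_T/I_n$, the class $e(\theta_i\otimes\gamma_i)$ acts as $e(\theta_i)$. So these classes form a regular sequence. By the Gysin sequences, $MU_T^*(X)$ has a finite filtration with quotients $R_A/I_n$, up to suspension. It therefore has both properties of Lemma 6.1.

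*Step 2: there is a map $X'\to X$ that is injective on $MU_T^*$, where $X'$ is a finite disjoint union of finite complexes, or pairs, of constant isotropy.*

We use induction on the number of subgroups of isotropy groups. Let $A$ be a maximal isotropy group. Choose $V$ with $V^A=0$ and with $V^{A'}\ne0$ for all other isotropy groups $A'$.

A power of $e(V)$ kills the kernel of $MU_T^*(X)\to MU_T^*(X^A)$. By Step 1, $MU_T^*(X)$ therefore has bounded $e(V)$-torsion.

For large $m$, consider the map
$$MU_T^*(X)\to MU_T^*(X^A)\oplus MU_T^*(X\times S(mV)).$$
An element of its kernel is $e(V)$-power torsion and is divisible by $e(V)^m$. So it is zero. Now apply the induction hypothesis to $X\times S(mV)$.

*Step 3.* The mapping cone of $X'\to X$ is again a finite pair $X''$ with isotropy in $\mathcal F$. There is an exact sequence
$$0\to MU_T^*(X)\to MU_T^*(X')\to MU_T^{*+1}(X'')\to0 .$$
For $j<r$, the module $H^j_J$ of the middle term is negligible by Step 1. So $H^j_J$ of the first term is negligible whenever $H^{j-1}_J$ of the last term is. The proposition follows by induction on $j$, for all pairs simultaneously. ∎

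### 6.3. Proof of Theorem 2.2 at odd primes

Embed $G$ in $U(N)$, let $T$ be the diagonal torus, and put $X=U(N)\times_GF$. The flag bundle $X_{hT}\to F_{hG}$ is onto on $MU_*$. So it suffices to show that $X_{hT}$ is good for every finite $T$-complex $X$ whose isotropy groups are finite $p$-groups.

We use induction on the number of elementary abelian subgroups with a fixed point. If the action is free, then $X_{hT}$ is finite. Otherwise let $E\neq1$ be maximal with $X^E\neq\emptyset$. Then $X^E$ has isotropy in $\mathcal F$.

Put $\mathcal M=MU^T_*(X^E)$. By equivariant duality, $\mathcal M$ is the cohomology of a finite pair with isotropy in $\mathcal F$. So Proposition 6.2 applies to it.

The space $X^E\times\prod_iS(\infty L_i)$ is free. Its filtration gives the local cohomology spectral sequence, as in [GM]:
$$H^*_J(\mathcal M)\Longrightarrow MU_*\big((X^E)_{hT}\big).$$
The bottom filtration is the image of $H_J^r(\mathcal M)$. It consists of the classes $\xi\times\prod S(m_iL_i)$ with $\xi\in\mathcal M$. Let $\mathcal P$ be its image in $MU_*(X_{hT})$.

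The relative homology of $(X,X^E)_{hT}$ is negligible, by induction on cells. Together with Proposition 6.2, this shows that $MU_*(X_{hT})/\mathcal P$ is killed by some $e(V)$ with $V^E=0$.

We claim that $e(\chi)\mathcal P=\mathcal P$ for every character $\chi$ that is nontrivial on $E$. Replace one of the $L_i$ by $\chi$, so that we again have a basis of $E^*$. The new ideal and $J$ have the same image in $R_A$ for every $A\in\mathcal F$. A product of the kernels of the maps $R_T\to R_A$ kills $\mathcal M$. So the two ideals give the same local cohomology of $\mathcal M$. The top group for the new ideal is $e(\chi)$-divisible, which proves the claim.

It follows that
$$MU_*(X_{hT})=\mathcal P+\ker e(V)=\mathcal P+\operatorname{im}MU_*\big((X\times S(V))_{hT}\big).$$

Every element of $\mathcal M$ is represented by a derived cycle. Indeed, take an equivariant map from a representation sphere to $X^E_+\wedge\mathrm{Th}(\gamma)$, and let $\Xi$ be the preimage of the total space of $\gamma$. Decompose $E$ by the basis dual to the $L_i$, so that $L_i$ has type $i$. Then $\mathcal P$ maps into the image of $\Sigma(X^E)$.

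By Proposition 3.2, $D\Omega_*(X_{hT})$ is now generated by positive classes and by classes from $X\times S(V)$ and from the spaces $X^E\times S(V_i)$. None of these spaces has an $E$-fixed point, so the induction hypothesis applies to them. ∎

## 7. Proofs of the main results

We return to integral coefficients. After inverting $|G|$, the space $F_{hG}$ is stably equivalent to the finite complex $F/G$. Sections 5 and 6 treat the finitely many primes dividing $|G|$. Choosing generators for each of these localizations proves Theorem 2.2.

*Proof of Theorem 1.2.* Let $\Gamma_0$ be a torsion-free normal subgroup of finite index. Put $G=\Gamma/\Gamma_0$ and $F=\underline E\Gamma/\Gamma_0$. Then $F_{hG}\simeq B\Gamma$. By Theorem 2.2, the module
$$\mathcal Q=D\Omega_*(B\Gamma)/k_*^+(B\Gamma)$$
is finitely generated over $k_*$.

In the oriented case $k_*=\mathbb Z$, so $\mathcal Q$ vanishes in large degrees. Theorem 2.1 gives (2).

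In the spin case, the $\beta$-power torsion of $\mathcal Q$ is a finitely generated module over $ko_*/\beta^a$ for some $a$. So it vanishes in large degrees. If $M\times\mathbb B^j$ is psc, then the class of $M$ in $\mathcal Q$ is killed by $\beta^j$. In large dimensions this class is therefore zero, and Theorem 2.1 gives (1). ∎

*Proof of Theorem 1.1.* Apply Theorem 1.2 to $\Gamma=G$. The vanishing of $\alpha(M)$ is necessary for psc. By [RS1], it implies that $M\times\mathbb B^j$ is psc for some $j$. ∎

*Proof of Corollary 1.3.* The algebra $\mathbb RG$ is a product of matrix algebras over $\mathbb R$, $\mathbb C$ and $\mathbb H$. Hence $KO_n(\mathbb RG)=0$ for $n\equiv3\pmod4$, and $M$ is psc by Theorem 1.1.

Piazza and Schick [PS] proved that a psc spin manifold of dimension $4j+3\geq7$, with torsion in its fundamental group, carries infinitely many psc metrics with distinct Cheeger–Gromov rho invariants. These metrics are pairwise non-bordant. ∎

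## 8. Open problems and future research directions

### 8.1. The size of the bound

The integer $n_0$ comes from several Noetherian arguments. It would be interesting to bound it in terms of the rank of $G$, or of the dimension of a faithful representation.

### 8.2. Other normal types

We have not treated non-orientable manifolds, nor non-spin manifolds with spin universal cover. Sections 4 and 5 already involve twisted spin structures. An extension to these cases would also need twisted versions of Theorem 2.1 and of the stable theorem in [RS1].

### 8.3. Rho invariants

The edge spaces of Section 4 record a specific psc metric on the manifold they replace. One may ask whether the rho invariants of this metric can be computed from the edge space by the methods of [PV].
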